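\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}

\title{The travel-time exponent $7/8$ for first-passage percolation\\
in the critical Ising landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Give each vertex of $\Z^2$ the passage time $a$ or $b$, where $0<a<b$,
according to its spin in the Ising model. Van den Berg and Kiss showed that,
above the critical temperature, the travel time over a distance $n$ has
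variance $O(n/\log n)$.

We determine the fluctuation exponent at the critical temperature. For all but
finitely many orientations of a line at distance $n$, the travel time to that
line has variance $n^{7/4+o(1)}$. The same holds between two vertices, in every
direction that does not meet a flat edge of the limit shape, and there the
error in the shape theorem is $n^{7/8+o(1)}$. We prove that these directions
form a nonempty open set, which contains the coordinate axes when $b/a$ is close
to $1$. No curvature assumption is made.
\end{abstract}

\noindent\emph{AMS subject classifications.} Primary 60K35; secondary 82B43, 82B27.

\noindent\emph{Key words.} First-passage percolation, fluctuation exponent,
critical Ising model, random-cluster model, greedy lattice animals.

\section{Introduction and statement of results}

Let $(\sigma_v,v\in\Z^2)$ be an Ising configuration and fix $0<a<b$. Put
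$t(v)=a$ if $\sigma_v=-1$ and $t(v)=b$ if $\sigma_v=+1$. The passage time of a
nearest-neighbor path is the sum of $t(v)$ over its vertices other than the
first. (Counting the first vertex too would affect none of our theorems.) The
travel time $T(x,y)$ is the least passage time of a path from $x$ to $y$, and a
minimizing path is a geodesic. The travel time to a set is defined likewise. We
write $|x|$ for the Euclidean norm.

A central problem of first-passage percolation is to find the exponent $\chi$
for which $\Var T(0,v)=|v|^{2\chi+o(1)}$. For independent passage times in the
plane the prediction is $\chi=1/3$, which has been confirmed in exactly solvable
directed models \cite{Jo}. On the undirected lattice, Benjamini, Kalai and
Schramm \cite{BKS} obtained the bound $C|v|/\log|v|$. Bounds with a power saving
have recently been proved for rotationally invariant models \cite{BSS,AB}. Exact
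orders are known in the critical case, where the time constant vanishes
\cite{DLW}, and for specially constructed ergodic weights \cite{BH}. See
\cite{ADH} for a survey, and \cite{AP} for the time constant under long-range
correlations.

Van den Berg and Kiss carried the bound of \cite{BKS} over to a class of
dependent weights. In the plane, their result for the Ising model is the
following.

\begin{theorem}[van den Berg and Kiss \cite{BK}]\label{thm-bk}
If the inverse temperature satisfies $\beta<\beta_c$, then
$\Var T(0,v)\le C|v|/\log|v|$ for $|v|\ge2$.
\end{theorem}

Their proof encodes the spins by independent variables, in such a way that a
spin rarely depends on many of them. At $\beta_c$ every finitary coding has
infinite expected volume \cite{BS}, and the method does not apply.

From now on $\sigma$ has the unique Ising distribution with $\beta=\beta_c$ and
zero external field. We show that the conclusion of Theorem~\ref{thm-bk} fails
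there, and we identify the exponent: $\chi=7/8$. To our knowledge, a positive
fluctuation exponent had not been determined before for undirected first-passage
percolation with bounded positive weights given by a standard lattice model.

The value is easy to guess. Spin correlations decay like $|x|^{-1/4}$, so a
\emph{fixed} segment of length $n$ has a passage time with variance of order
$n^{7/4}$. This variance is carried by a fractal set of density $n^{-1/8}$. A
geodesic is chosen after the spins are known, and by bending on a negligible
part of its length it might follow that set or avoid it. Our task is to show
that such behavior does not change the exponent.

The next two subsections give the results that can be stated without reference
to the limit shape. They are derived in Section~\ref{sec-special} from the main
theorems, which are stated in Section~\ref{sec-main}.
Section~\ref{sec-tools} contains the tools, above all the estimates on how often
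a path meets a random-cluster component. The two main theorems are proved in
Sections~\ref{sec-exponent} and~\ref{sec-flat}.

\subsection{The travel time to a line}

\begin{theorem}\label{thm-line}
Let $0<a<b$. For all but finitely many unit vectors $u$,
\[
\Var T\bigl(0,\{x:u\cdot x\ge n\}\bigr)=n^{7/4+o(1)}\qquad(n\to\infty).
\]
\end{theorem}

\subsection{The travel time between two vertices}

\begin{theorem}\label{thm-point}
Let $0<a<b$. There is a nonempty open set $U$ of unit vectors such that
\[
\Var T(0,v)=|v|^{7/4+o(1)}
\]
whenever $|v|\to\infty$ with $v/|v|$ in a compact subset of $U$. There is an
absolute constant $\delta_0>0$ such that $U$ contains the coordinate directions
if $b/a<1+\delta_0$.
\end{theorem}

\subsection{Statement of the main results}\label{sec-main}

Let $[x]$ be a lattice point nearest to $x\in\R^2$, chosen by a rule invariant
under lattice translations. By subadditivity,
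$\mu(x)=\lim_n\E T(0,[nx])/n$ is a norm, and $\E T(0,v)\ge\mu(v)$ for
$v\in\Z^2$. The limit shape is $\B=\{\mu\le1\}$. A vector $p$ \emph{supports}
$\B$ at $e\in\partial\B$ if $p\cdot e=1$ and $p\cdot x\le\mu(x)$ for all $x$. A
\emph{flat edge} is a maximal segment of positive length in $\partial\B$,
endpoints included. A point of $\partial\B$, or its direction, is
\emph{regular} if it lies on no flat edge.

Events indexed by $n$ are called \emph{very likely} if their complements have
probability at most $C\exp(-n^c)$ for some $C,c>0$.

\begin{theorem}\label{thm-main}
Let $e\in\partial\B$ be regular, and consider either of the following cases.
\begin{itemize}
\item[(a)] $T_n=T(0,v_n)$ and $\mu_n=\mu(v_n)$, where $v_n/n\to e$.
\item[(b)] $T_n=T(0,\{x:p\cdot x\ge n\})$ and $\mu_n=n$, where $p$ supports
$\B$ at $e$.
\end{itemize}
Then, for every $\ep>0$,
\begin{gather}
|T_n-\mu_n|\le n^{7/8+\ep}\quad\text{is very likely},\label{eq-upper}\\
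\sup_{s\in\R}\PP\bigl(|T_n-s|\le n^{7/8-\ep}\bigr)\longrightarrow0.
\label{eq-lower}
\end{gather}
In particular $\Var T_n=n^{7/4+o(1)}$, and $\log|T_n-\mu_n|/\log n\to7/8$ in
probability.
\end{theorem}

Convexity alone does not provide any regular point, since $\B$ might be a
polygon. The second theorem rules this out.

\begin{theorem}\label{thm-flat}
There is an absolute constant $\theta_0>0$ such that, for all $0<a<b$:
\begin{itemize}
\item[(i)] every flat edge subtends an angle of at least $\theta_0$ at the
origin;
\item[(ii)] at an endpoint of a flat edge, $\B$ has only one supporting vector.
\end{itemize}
Consequently the flat edges are pairwise disjoint and finite in number, and the
regular points form a nonempty open subset of $\partial\B$.
\end{theorem}

\begin{remarks}
(a) We expect that there are no flat edges, so that Theorem~\ref{thm-main}
covers every direction. We have not proved this. We do prove that in a
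direction interior to a flat edge the variance would be at most $|v|^{o(1)}$
(Proposition~\ref{prop-quiet}). We also do not know whether the $o(1)$ in the
exponents can be removed.

(b) Flat edges occur for some independent weights \cite{DL}. For independent
exponential weights, strict convexity of the planar shape is the subject of the
preprint \cite{OA}; see also \cite{JRS}. Crossings of thin tubes, which appear
in Section~\ref{sec-flat}, are a tool in that line of work as well. We use none
of its results.
\end{remarks}

\section{Proofs of Theorems \ref{thm-line} and \ref{thm-point} from Theorems
\ref{thm-main} and \ref{thm-flat}}\label{sec-special}

\subsection{Proof of Theorem \ref{thm-line}}
Discard the finitely many $u$ that are normal to a flat edge. For any other $u$,
a positive multiple $p$ of $u$ supports $\B$ at some point $e$. If $e$ were on a
flat edge, its only supporting vector would be normal to that edge, by
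Theorem~\ref{thm-flat}(ii). So $e$ is regular, and Theorem~\ref{thm-main}(b)
applies.\qed

\subsection{Proof of Theorem \ref{thm-point}}
Let $U$ be the set of regular directions. The first assertion follows from the
two main theorems and compactness. Suppose that a flat edge meets the horizontal
axis. It then meets its mirror image in that axis, and so coincides with it.
Thus the edge is vertical, and $\mu(1,s)=\mu(1,0)$ for $s=\tan(\theta_0/2)$.
Now $\mu(1,s)\ge a(1+s)$, while the straight path gives $\mu(1,0)\le(a+b)/2$.
Hence $b/a\ge1+2s$, and we may take $\delta_0=2s$.\qed

\section{Ingredients for the proofs of Theorems \ref{thm-main} and
\ref{thm-flat}}\label{sec-tools}

We write $\La_r(z)=z+[-r,r]^2$ and $\La_r=\La_r(0)$, and omit integer parts
where they are harmless. The constants $c,C>0$ may change from line to line.
They may depend on $a,b$ and on parameters already fixed, but never on the
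scale.

Every geodesic $\pi$, for every spin configuration, satisfies
\begin{equation}\label{eq-tame}
|i-j|\le(2b/a)\,|\pi_i-\pi_j|\qquad\text{for all }i,j.
\end{equation}
We call a path with this property \emph{tame}. A tame path has at most $Cr$
vertices in any box of radius $r\ge1$. It also follows that $T(x,y)$ depends
only on the spins within distance $C|x-y|$ of $x$.

\subsection{The random-cluster representation}

Let $\phi$ be the critical random-cluster (FK) measure on $\Z^2$ with $q=2$, and
$\phi^1_D$ the wired measure on a finite domain $D$. The spins are obtained by
giving the clusters of $\phi$ independent fair signs. We use the FKG inequality,
the domain Markov property and the comparison of boundary conditions freely;
see \cite{Gr}. The following crossing and one-arm estimates are from
\cite{DHN}, together with quasi-multiplicativity (see \cite{CDH}).

\begin{itemize}
\item[(F1)] Given any states of the edges outside the annulus
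$\La_{2r}\setminus\La_r$, the probability that it contains an open circuit
around $\La_r$ is at least $c$. The same holds for dual circuits, and for open
crossings of rectangles of fixed aspect ratio.
\item[(F2)] For $s\ge2r$, the $\phi$-probability that an open path joins $\La_r$
to $\partial\La_s$ is at least $c(r/s)^{1/8}$. Given any states of the edges
outside $\La_s\setminus\La_r$, it is at most $C(r/s)^{1/8}$.
\end{itemize}

The next two lemmas are standard consequences.

\begin{lem}\label{lem-couple}
The Ising measures on $D$ with any two assignments of boundary spins can be
coupled, together with $\omega\sim\phi_D^1$, so that they agree at all vertices
that $\omega$ does not join to the boundary.
\end{lem}

\begin{proof}
For given boundary spins, the FK edges have law $\phi^1_D$ conditioned on the
decreasing event that no open path joins opposite boundary spins. Sample the two
edge configurations and $\omega$ one edge at a time, using common uniform
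variables, and always choosing an edge incident to the current boundary cluster
of $\omega$. By FKG, $\omega$ dominates the other two on the sampled edges. When
no such edge remains, all edges leaving this cluster are closed in all three
configurations. On the rest of $D$ the laws are the same free measure, so we can
use the same edges and signs there.
\end{proof}

\begin{lem}\label{lem-mix}
Let $s\ge2r$ and let $f\ge0$ be a function of the spins in $\La_r$. Then
\[
\kappa^{-1}\E f\le\E[f\mid\sigma_v,\ v\notin\La_s]\le\kappa\,\E f ,
\]
where $\kappa=\kappa(s/r)$ is bounded and tends to $1$ as $s/r\to\infty$.
\end{lem}

\begin{proof}
Let $Z(\eta,\xi)$ be the partition function of the annulus with inner spins
$\eta$ and outer spins $\xi$. The FKG lattice condition is preserved by taking
marginals, so
\[
1\le\frac{Z(\eta,\xi)Z(-,-)}{Z(\eta,-)Z(-,\xi)}
\le\frac{Z(+,+)Z(-,-)}{Z(+,-)Z(-,+)} .
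\]
The right side is $q_0^{-2}$, where $q_0$ is the wired probability that no open
path crosses the annulus. By (F1) and (F2), $q_0\ge c$, and $q_0\to1$ as
$s/r\to\infty$. We may take $\kappa=q_0^{-4}$.
\end{proof}

\subsection{Greedy lattice animals}

As in \cite{BK}, sums along a geodesic are bounded by maxima over lattice
animals. An exponential bound is enough here. For $Y\ge0$ put
$\|Y\|_*=\inf\{s>0:\E e^{Y/s}\le2\}$. An \emph{animal} is a finite subset of
$\Z^2$ that is connected when diagonal steps are allowed.

\begin{lem}\label{lem-animal}
Let $Y_z\ge0$, $z\in\Z^2$, satisfy
$\E[e^{Y_z/s}\mid Y_{z'},\ |z'-z|_\infty\ge D]\le D$ for some integer $D$. Let
$N(k)$ be the largest value of $\sum_{z\in\zeta}Y_z$ over animals $\zeta$ that
meet $\La_k$ and have at most $k$ points. Then, with $C=C(D)$,
\[
\E\exp\bigl(N(k)/(D^2s)\bigr)\le e^{Ck},\qquad\E N(k)\le Csk .
\]
\end{lem}

\begin{proof}
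Split a fixed animal into $D^2$ residue classes and apply H\"older's inequality.
Then sum over the at most $e^{Ck}$ animals. The second bound follows by Jensen's
inequality.
\end{proof}

By Lemma~\ref{lem-mix}, the hypothesis holds if $Y_z$ depends on the spins in
$\La_{Cr}(rz)$ and $\|Y_z\|_*\le s$. For indicators of probability at most
$\delta\le 1/2$ we can take $s=1/\log(1/\delta)$. When a tame path of $n\ge r$
steps is cut into pieces with a number of steps comparable to $r$, it meets an
animal of at most $Cn/r$ boxes of side $r$, and at most $C$ pieces start in each
box. The lemma will always be applied in this way.

\subsection{How often a path meets a cluster}

Fix a direction $e$. A set $S\subset\Z^2$ is \emph{$(\theta,\ell)$-narrow} about
$e$ if
\[
\operatorname{dist}(x-y,\R e)\le\theta\max(|x-y|,\ell)
\qquad\text{for all }x,y\in S .
\]
A narrow path may still bend, by a small angle, at every place and on every
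scale. We show that this freedom has little effect on the number of its vertices
in a large cluster. All the estimates are uniform in $e$.

We begin with a straight line. The computation is the usual one for the moments
of the magnetization; compare \cite{CGN}.

\begin{lem}\label{lem-line}
Let $m,K\ge2$, and let $J$ be the set of lattice points of $\La_K$ within
distance $D$ of a line. For $j\in J$, let $I_j$ indicate that an open path joins
$\La_{2r}(rj)$ to $\partial\La_{Kr}(rj)$. Let $Y_j\ge0$ be an increasing
function of the edges in $\La_{2r}(rj)$, with $L^m$ norm at most $1$ under the
wired measure of that box. Then, under $\phi^1_{\La_{2Kr}}$,
\[
\Bigl\|\sum_{j\in J}I_jY_j\Bigr\|_m\le C(m,D)\,K^{7/8}.
\]
\end{lem}

\begin{proof}
Given $j_1,\dots,j_m\in J$, put
$d_i=\min(K,1+\min_{l\ne i}|j_i-j_l|_\infty)$. For each $i$ with $d_i\ge20$,
take the annulus about $rj_i$ with radii $3r$ and $d_ir/3$. These annuli are
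disjoint from one another and from all the boxes $\La_{2r}(rj_l)$. Given the
edges outside these $m$ boxes, $\prod_iY_{j_i}$ has mean at most $1$, by
H\"older's inequality and monotonicity. So (F2) gives
\[
\E\prod_iI_{j_i}Y_{j_i}\le C\prod_id_i^{-1/8}.
\]
Send each index $i$ to an index $l\ne i$ with $j_l$ nearest to $j_i$, breaking
ties by a fixed order on unordered pairs. All cycles of this map have length
two. Fix the map and sum over the $j_i$, starting from the leaves. An index
outside the cycles contributes at most $CK^{7/8}$, and a cycle at most
$CK\cdot K^{3/4}$. The total is at most $CK^{7m/8}$.
\end{proof}

For a translation-invariant family of vertex sets, let $Z_r$ be the largest
number of vertices that one set of the family has in $\La_r$ and that are joined
to $\partial\La_{2r}$ by open paths. This is an increasing function of the edges
in $\La_{2r}$. We consider it under $\phi^1_{\La_{2r}}$, and write $Z_r(j)$ for
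its translate by $rj$.

\begin{lem}\label{lem-few}
Let $\ep\in(0,1)$ and let $m\ge2/\ep$ be an integer. There is $K$ such that, for
the family of $(1/K,\ell)$-narrow sets and all $r=\ell K^k$, $k\ge0$,
\[
\|Z_r\|_m\le9\ell^2r^{7/8+\ep}.
\]
\end{lem}

\begin{proof}
The case $k=0$ is trivial. For $r\ge\ell$, the part of a narrow set in
$\La_{Kr}$ lies within distance $4r$ of one of $CK$ fixed lines parallel to $e$.
So $Z_{Kr}$ is at most the largest of $CK$ sums $\sum_{j\in J}I_jZ_r(j)$. By
Lemma~\ref{lem-line}, $\|Z_{Kr}\|_m\le C(m)K^{1/m+7/8}\|Z_r\|_m$. The factor is
at most $K^{7/8+\ep}$ when $K$ is large.
\end{proof}

For paths that are merely tame we get some power saving. The idea that a short
path must be straight on some scale, and must then leave the cluster, goes back
to Aizenman and Burchard \cite{AiB}.

\begin{lem}\label{lem-tame}
For the family of tame paths there are $K$ and $c>0$ such that
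$\PP(Z_r>r^{1-c})\le Cr^{-8}$ for all powers $r$ of $K$.
\end{lem}

\begin{proof}
Let $N$ be the largest number of boxes $\La_r(rj)$, with $j\in\La_K$ and
$I_j=1$, that one tame path meets. Then $N\le CK$ and
$Z_{Kr}\le N\max_jZ_r(j)$. We first show that $N\le K/4$ with high probability.

Fix a large integer $L$, put $r_i=L^ir$ for $1\le i\le L^3+1$, and let $K$ be
much larger than $L^{L^3+1}$. Consider the grid boxes of radius $r_{i+1}$ that
meet $\La_{3Kr/2}$. Call such a box \emph{bad} if some segment of length at most
$r_{i+1}$ starting in it passes within $3r_i$ of more than $L^{15/16}$ grid
boxes of radius $r_i$ whose doubles are joined by open paths to distance
$10r_{i+1}$. It is enough to consider $CL^2$ lines. By Lemma~\ref{lem-line} with
$m=64$, a box is bad with probability at most $1/L$, whatever the states of the
edges at distance more than $Cr_{i+1}$ from it.

The relevant part of a tame path has at most $CKr$ steps. Discard its last
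incomplete piece of $r_{L^3+1}$ steps, which meets $o(K)$ boxes $\La_r(rj)$. Let
$w_i(s)$ be the average velocity of the path over the piece of $r_i$ steps
containing time $s$. The differences $w_i-w_{i+1}$ are orthogonal and
$|w_1|\le1$. Hence, for some $i\le L^3$,
\[
\int|w_i-w_{i+1}|^2\,ds\le CKr/L^3 .
\]
A piece of $r_{i+1}$ steps on which the mean of $|w_i-w_{i+1}|^2$ is at most
$L^{-2}$ stays within $3r_i$ of its chord. The other pieces have total length at
most $CKr/L$.

By Lemma~\ref{lem-animal}, outside an event of probability $e^{-c(L)K}$, the
pieces starting in bad boxes have total length at most $CKr/\log L$, for every
$i$ and every tame path. Each remaining piece meets at most $CL^{15/16}L^i$
boxes $\La_r(rj)$ with $I_j=1$. Altogether,
\[
N\le CK\bigl(L^{-1}+(\log L)^{-1}+L^{-1/16}\bigr)+o(K)\le K/4 .
\]
Opening all edges of one box $\La_{2r}(rj)$ changes the status of at most $C$
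boxes on each scale. So the same bound holds for the value of $N$ after this
change. That value is at least $N$ and does not depend on the edges in
$\La_{2r}(rj)$. Conditioning on the other edges and summing over $j$ gives
\[
\|Z_{Kr}\|_m^m\le
9K^2\bigl((K/4)^m+(CK)^me^{-c(L)K}\bigr)\|Z_r\|_m^m .
\]
For $m=\lceil\sqrt K\rceil$ and $K$ large, this yields
$\|Z_{Kr}\|_m\le(K/2)\|Z_r\|_m$. Thus $\|Z_r\|_m\le9r^{1-2c}$ with
$2c=1/\log_2K$. Since $cm\ge8$ for large $K$, Markov's inequality finishes the
proof.
\end{proof}

The next lemma is the matching lower bound for narrow paths. It resembles the
results on simultaneous projections of fractal percolation \cite{PR}. Here the
union bound must cover curves rather than lines.

\begin{lem}\label{lem-many}
For $\ep\in(0,1/2)$ there are $\theta,c,C>0$, depending only on $\ep$, with the
following property. Let $\ell\ge C$ and $|v|\ge C\ell$. Given any states of the
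edges outside $\La_{5|v|}$, with probability at least $c$ there is a cluster,
contained in $\La_{5|v|}$, that has at least $c(|v|/\ell)^{7/8-\ep}$ vertices on
every path that is $(\theta,\ell)$-narrow about $v$ and comes within
$\theta|v|$ of both $0$ and $v$.
\end{lem}

\begin{proof}
We choose large integers $K$, $N_0$ and $j$, in this order. Put $e=v/|v|$, let
$e^\perp$ be a unit vector orthogonal to $e$, and set
\[
B=\lceil K^{7/8-\ep}\rceil,\qquad N_k=N_0B^k,\qquad
r_k=\frac{|v|}{20N_0K^k},\qquad\theta=\frac{1}{10^4N_0K^{j+1}} .
\]
We use only generations $k$ with $r_k\ge\ell$. A \emph{node} of generation $k$
will be a lattice point $z$ for which $\La_{2r_k}(z)\setminus\La_{r_k}(z)$
contains an open circuit. Let $\Gamma_z$ be the outermost one.

\emph{Construction.} Generation $0$ consists of the points $[iv/(N_0+1)]$,
$1\le i\le N_0$. By (F1) and FKG, with probability at least $c(N_0)$ their
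circuits exist and are connected to each other inside $\La_{2|v|}$. We condition
on this event, which does not depend on the edges inside the circuits.

The later generations depend on \emph{labels}, one for each generation and each
rank in it. A label is an integer $i$ with $|i|\le1/\theta$. For a node $z$ of
generation $k$ it specifies the line $z+i\theta r_ke^\perp+\R e$.

Fix the labels, and let $z$ be a node of generation $k$. Its \emph{guide} is the
line of its ancestor in generation $k-j$, or the line $\R e$ if $k<j$. Let $z^*$
be the projection of $z$ on its guide if this is within $r_k/10$ of $z$, and let
$z^*=z$ otherwise. The \emph{candidates} of $z$ are the points
$[z^*+10ir_{k+1}e]$, $1\le i\le K/20$. Their boxes of radius $2r_{k+1}$ are
disjoint and lie in $\La_{r_k}(z)$. A candidate \emph{succeeds} if its circuit
exists and is joined to $\Gamma_z$ by an open path. Generation $k+1$ consists of
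the first $N_{k+1}$ successful candidates in a fixed order. If there are too
few, the construction fails.

\emph{No choice of labels fails.} Generations up to $k$ are determined without
looking inside the circuits of generation $k$. Given everything else, the
interiors of these circuits carry independent wired measures. By (F1), (F2) and
FKG, a candidate succeeds with probability at least $cK^{-1/8}$. For large $K$,
each node therefore has at least $2B$ successful candidates on average. By
Hoeffding's inequality, the probability of failure at generation $k+1$ is at
most $\exp(-N_k/K^2)$.

This failure depends only on the labels of generations up to $k-j$. For
$k\ge j$ they can be chosen in at most $(3/\theta)^{2N_{k-j}}$ ways. Choose
$N_0$ so that $\sum_k\exp(-N_k/(2K^2))\le1/2$, and then $j$ so that
$2B^{-j}\log(3/\theta)\le1/(2K^2)$. With conditional probability at least $1/2$,
the construction then works for all choices of labels at once. All its circuits
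belong to one cluster. By (F1), with a further conditional probability at least
$c$, a dual circuit confines that cluster to $\La_{5|v|}$.

\emph{Following a path.} Let $\pi$ be a path as in the statement. We choose
labels inductively so that each node of generation $k$ is within $r_k/20$ of a
vertex of $\pi$. Give such a node $z$ a label whose line passes within
$\theta r_k$ of that vertex. By narrowness, every vertex of $\pi$ whose
$e$-coordinate is within $3r_k$ of that of $z$ lies within $6\theta r_k$ of this
line. This distance is less than $r_{k+j+1}/40$. In the same way, the vertices
of $\pi$ with $e$-coordinate in $[0,|v|]$ lie within $3\theta|v|<r_j/40$ of
$\R e$.

It follows that each node of generation $k$ is within $r_k/10$ of its guide.
Since $\pi$ attains every relevant $e$-coordinate up to an error of $1$, each
candidate is within $r_{k+1}/20$ of $\pi$. This completes the induction.

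So $\pi$ crosses, and hence meets, each of the $N_k$ disjoint circuits of the
last generation. For that generation $N_k\ge c(|v|/\ell)^{7/8-\ep}$.
\end{proof}

\subsection{A rough rate of convergence}

Write $h(x)=\E T(0,x)$.

\begin{prop}\label{prop-rough}
There is $c_0>0$ such that
$Y_n:=\max_{x,y\in\La_n}|T(x,y)-\mu(y-x)|$ is very likely to be at most
$n^{1-c_0}$, and $\|Y_n\|_*\le Cn^{1-c_0}$.
\end{prop}

\begin{proof}
Let $x\in\La_{2n}$, let $r=\lfloor n^{1/2}\rfloor$, and let $d$ be a power of
the constant $K$ of Lemma~\ref{lem-tame} comparable to $n^{1/4}$. For
$0\le s<r$, take the grid of rows and columns congruent to $s$ modulo $r$. Let
$T^s$ be the least passage time of a tame path from $0$ to $x$ having at most
$Cnd/r$ vertices within distance $4d$ of this grid. We ignore any $s$ for which
there is no such path. Averaging over $s$ shows that every tame path qualifies
for some $s$. Hence $T(0,x)=\min_sT^s$.

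Condition on the spins of the grid. In each cell, use Lemma~\ref{lem-couple} to
compare with the measure that has $+$ spins on the grid. There are $Cn^{3/2}$
relevant boxes $\La_d(dj)$ whose doubles avoid the grid. For each of them,
$Z_d(j)>d^{1-c}$ has probability at most $Cn^{-2}$, given the edges outside its
double. It is thus very likely that this happens for at most $n^{1/2}$ of them.
In that case the two values of $T^s$ differ by at most
\[
C\bigl(nd/r+nd^{-c}+n^{1/2}d\bigr)\le Cn^{1-c'}.
\]

With $+$ spins on the grid, the cells are independent. Talagrand's convex
distance inequality \cite{Ta} gives the following for a function $f$ of
independent variables. If for each $\xi$ there are $c_i\ge0$ with
$\sum c_i^2\le w$ and $f(\xi')\le f(\xi)+\sum_{i:\xi_i'\ne\xi_i}c_i$ for all
$\xi'$, then $\PP(|f-\operatorname{med}f|\ge u)\le4e^{-u^2/4w}$. For $T^s$, let
$c_i$ be $b$ times the number of vertices of a minimizing path in cell $i$. Then
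$w=Cnr$ works. So each $T^s$, and hence $T(0,x)$, is very likely to be within
$n^{1-c}$ of a constant. As $T(0,x)\le Cn$, we conclude that
\begin{equation}\label{eq-conc}
\max_{x,y\in\La_n}|T(x,y)-h(y-x)|\le n^{1-c}\quad\text{is very likely.}
\end{equation}
After decreasing $c$, the left side also has $\|\cdot\|_*$ at most $Cn^{1-c}$.

It remains to compare $h$ with $\mu$. We use Alexander's convex hull argument
\cite{Al}. Cut a geodesic from $0$ to $Nx$ into pieces of $r$ steps, the last
possibly shorter. Let $\lambda_y$ be $1/N$ times the expected number of pieces
with displacement $y$. Then $x=\sum_y\lambda_yy$. By \eqref{eq-conc} on scale
$r$ and Lemma~\ref{lem-animal}, for large $N$,
\[
\sum_y\lambda_yh(y)\le\mu(x)+Cnr^{-c}.
\]
The minimum of the left side over nonnegative $\lambda$ with
$\sum\lambda_yy=x$ is attained with at most two nonzero coefficients. Rounding
them down and using subadditivity gives $h(x)\le\mu(x)+Cnr^{-c}+Cr$. Since
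$h\ge\mu$, the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-exponent}

\subsection{Informal sketch}

The rough rate forces a geodesic in a regular direction to be narrow on all
scales above an arbitrarily small power of $n$. We may then minimize over narrow
paths only.

For the upper bound we reveal the spins column by column, in dyadic order. A
column in the middle of a strip of width $r$ influences only the vertices of the
boundary cluster of that strip. A narrow path has at most about $r^{7/8}$ of
these. Thus the variance is at most about $\sum_r(n/r)r^{7/4}$, where $r$ runs
over powers of two, and this is of order $n^{7/4}$.

For the lower bound we change the sign of a cluster that every narrow path meets
about $n^{7/8}$ times.

\subsection{Detailed proof}

In case (a) all the estimates below are uniform over compact sets of regular
directions. In Section~\ref{sec-mean} we use that the set of regular directions
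is open. The proof of this in Section~\ref{sec-flat} does not rely on the
present section.

\subsubsection{Geodesics are narrow}

A \emph{chord} of a path is a vector $y-x$, where $x$ and $y$ are vertices of
the path and $x$ comes first.

\begin{lem}\label{lem-narrow}
For all $\theta,\eta>0$ the following is very likely. Every chord of length at
least $n^\eta$, of every geodesic for $T_n$, makes an angle of at most $\theta$
with $e$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop-rough} and a union bound, it is very likely that
\[
|T(x,y)-\mu(y-x)|\le\max(|x-y|,n^\eta)^{1-c_0}
\qquad\text{for all }x,y\in\La_{Cn}.
\]
We work on this event. Regularity and compactness give the following fact. If
$q_n$ supports $\B$ at a point tending to $e$, and
$\mu(y_n)-q_n\cdot y_n=o(|y_n|)$, then the direction of $y_n$ tends to that of
$e$.

The direction of the endpoint $z$ of the geodesic tends to that of $e$. In case
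(b) this follows from the fact just stated, because $p\cdot z\ge n$ and
$\mu(z)\le n+o(n)$.

Put $n_0=n$ and $n_{k+1}=n_k^{1-c_0/2}$. Suppose that $n_k\ge n^\eta$, and let
$y-x$ be a chord of length at least $n_{k+1}$. Suppose also that $x,y$ lie
between vertices $x',y'$ with $|y'-x'|\le Cn_k$, and that the direction of
$y'-x'$ is within $o(1)$ of that of $e$. Let $q$ support $\B$ in the direction
of $y'-x'$. The function $\mu(w)-q\cdot w$ is nonnegative, and travel times add
along a geodesic. Splitting at $x$ and $y$, we get
\[
\mu(y-x)-q\cdot(y-x)\le Cn_k^{1-c_0}=o(|y-x|).
\]
So the direction of $y-x$ is also within $o(1)$ of that of $e$.

For $k=0$ take $x'=0$ and $y'=z$. This treats all chords of length at least
$n_1$. For $k\ge1$, by \eqref{eq-tame}, a chord shorter than $n_k$ lies inside
one of length between $n_k$ and $Cn_k$, which has already been treated. A
bounded number of steps reaches the length $n^\eta$.
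\end{proof}

Fix a small $\ep>0$ and put $\ell=\lceil n^\ep\rceil$. For a small $\theta>0$,
let $\tilde T$ be the least passage time of a path from $0$ to the target that
lies in $\La_{C_1n}$ and is $(\theta,\ell)$-narrow about $e$. Here $C_1$ is so
large that the box contains all geodesics. By Lemma~\ref{lem-narrow}, for each
fixed $\theta$,
\begin{equation}\label{eq-restrict}
\tilde T=T_n\quad\text{is very likely.}
\end{equation}

\subsubsection{Concentration around the mean}

By symmetry, assume that $e$ makes an angle of at most $\pi/4$ with the
horizontal axis. Take $m\ge2/\ep$, take $K$ from Lemma~\ref{lem-few}, and let
$\theta\le\min(1/K,1/10)$. Let $2^J$ be the least power of two exceeding
$2C_1n$.

First reveal the spins on and outside the boundary of $\La_{2^J}$. Then, for
$r=2^J,2^{J-1},\dots,1$, reveal one at a time the remaining columns whose
abscissa is a multiple of $r$. Consider the martingale of conditional
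expectations of $\tilde T$.

A column revealed at stage $r$ bisects a strip of width $2r$ whose boundary is
already known. Its spins do not affect the conditional law outside that strip.
Apply Lemma~\ref{lem-couple} in the two halves of the strip. The martingale
increment is then at most $b$ times the wired expectation of the largest number
of vertices that an admissible path has in the boundary clusters, boundaries
included.

By narrowness, an admissible path has at most $C\ell^2$ vertices within distance
$4\ell$ of the three bounding columns. For $d=\ell K^k$, its vertices at
distance between $4d$ and $4Kd$ from these columns are covered by at most $C$
boxes $\La_d(dj)$ whose doubles lie inside a half-strip. The boxes depend on the
path, but there are at most $Cn^2$ possible ones. So Lemma~\ref{lem-few} gives
\[
\E\max_jZ_d(j)\le(Cn^2)^{1/m}\,9\ell^2d^{7/8+\ep}.
\]
Summing over $d\le r$, we see that the increment is bounded deterministically by
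$Cn^{4\ep}r^{7/8}$. The first increment satisfies the same bound with $r=2^J$,
since admissible paths stay at distance $C_1n$ from the boundary of the box.

There are at most $Cn/r$ columns at stage $r$. The squares of the bounds
therefore sum to at most $Cn^{7/4+8\ep}$. By Azuma's inequality and
\eqref{eq-restrict}, and since $\ep$ is arbitrary, for every $\ep>0$,
\begin{equation}\label{eq-mean}
|T_n-\E T_n|\le n^{7/8+\ep}\quad\text{is very likely.}
\end{equation}

\subsubsection{The mean, and the proof of (\ref{eq-upper})}\label{sec-mean}

We repeat Alexander's argument with the better bound \eqref{eq-mean}. Let $x$ be
a large lattice point whose direction is in a compact set of regular directions.
Put $r=|x|^{1-\ep}$ and $N=\lceil|x|^{1/c_0}\rceil$. Cut a geodesic from $0$ to
$Nx$ into pieces having between $r$ and $2r$ steps. The following three
statements are very likely, and so they hold together in some configuration.
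\begin{itemize}
\item $T(0,Nx)\le N\mu(x)+N$, by Proposition~\ref{prop-rough}.
\item The displacement of every piece has a direction within $o(1)$ of that of
$x$, by Lemma~\ref{lem-narrow}.
\item A piece with displacement $y$ takes time at least $h(y)-Cr^{7/8+\ep}$, by
\eqref{eq-mean} and a union bound.
\end{itemize}
As in Proposition~\ref{prop-rough}, we obtain $x=\lambda_1y_1+\lambda_2y_2$,
where $\lambda_i\ge0$, the $y_i$ are displacements of pieces, and
\[
\lambda_1h(y_1)+\lambda_2h(y_2)\le\mu(x)+C|x|^{7/8+2\ep}.
\]
Let $x'=\{\lambda_1\}y_1+\{\lambda_2\}y_2$, with braces denoting fractional
parts. This is a lattice point with $|x'|\le4r$. It is zero or has a direction
within $o(1)$ of that of $x$. Since $\mu(x')\le\sum_i\{\lambda_i\}h(y_i)$,
subadditivity gives
\[
h(x)-\mu(x)\le C|x|^{7/8+2\ep}+h(x')-\mu(x').
\]
After a bounded number of repetitions, the remainder is shorter than
$|x|^{1/2}$. Hence $0\le h(x)-\mu(x)\le|x|^{7/8+o(1)}$. With \eqref{eq-mean},
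this proves \eqref{eq-upper} in case (a).

In case (b), apply case (a) to a point of the target near $ne$ for the upper
bound on $T_n$. For the lower bound, apply it to all possible endpoints $z$ with
direction near that of $e$, and use $\mu(z)\ge p\cdot z\ge n$.

\subsubsection{The lower bound, and completion of the proof}

Fix a large $M$. On the segment from $0$ to $ne$, choose $M$ equally spaced
subsegments of length $n|e|/(100M)$. The boxes that Lemma~\ref{lem-many}
attaches to them are disjoint. Take $\theta$ in the definition of $\tilde T$ so
small, depending on $M$ and $\ep$, that every admissible path meets the
requirements of that lemma for all the subsegments.

The number of subsegments that have a cluster as in the lemma dominates a
binomial variable with parameters $M$ and $c$. So it is at least $cM/2$, outside
an event of probability $e^{-c'M}$. These clusters are distinct.

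Condition on the edges and on the signs of all other clusters. Changing one of
the remaining signs from $-$ to $+$ increases the passage time of every
admissible path, and hence $\tilde T$, by more than $2n^{7/8-3\ep}$ for large
$n$. The sign vectors with $|\tilde T-s|\le n^{7/8-3\ep}$ thus form an
antichain. By Sperner's theorem and \eqref{eq-restrict},
\[
\limsup_{n\to\infty}\ \sup_s\PP\bigl(|T_n-s|\le n^{7/8-3\ep}\bigr)
\le CM^{-1/2}+e^{-c'M}.
\]
Letting $M\to\infty$ proves \eqref{eq-lower}. Since $T_n\le Cn$, the assertion
about the variance follows from \eqref{eq-upper} and \eqref{eq-lower}.\qed

\section{Proof of Theorem \ref{thm-flat}}\label{sec-flat}

We first show that a flat edge leaves no room for polynomial fluctuations. We
then show that a short edge, or an edge ending in a corner, would produce them
through Lemma~\ref{lem-many}.

Fix a flat edge with endpoints $e_+,e_-$ and supporting vector $p$. The
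endpoints are extreme points of $\B$. Put $e=e_++e_-$. For $x,y\in\R^2$ define
the \emph{gain}
\[
G(x,y)=p\cdot([y]-[x])-T([x],[y]).
\]
It satisfies $G(x,z)\ge G(x,y)+G(y,z)$, with equality along geodesics. It is
decreasing in the spins, and $\E G(x,y)\le0$.

Let $\mathcal K$ be the cone spanned by $e_++\gamma e_-$ and $e_-+\gamma e_+$,
for some $\gamma\in(0,1)$. With $x,y$ ranging over the real points of $\La_r$,
set
\[
A_r=\max_{x,y}G(x,y),\qquad B_r=\max_{y-x\in\mathcal K}\bigl(-G(x,y)\bigr),
\qquad D_r=\max(A_r,B_r),\qquad R(r)=\|D_r\|_* .
\]
All these quantities are nonnegative, since $x=y$ is allowed.

\subsection{Fluctuations along a flat edge}

\begin{prop}\label{prop-quiet}
$R(r)\le r^{o(1)}$.
\end{prop}

\begin{proof}
To bound $A_{Kr}$, cut a geodesic into pieces of diameter at most $r/2$. To
bound $B_{Kr}$, cut a straight segment in the same way. Lemma~\ref{lem-animal}
then gives, for $K\ge1$,
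\begin{equation}\label{eq-sub}
\E\exp\bigl(D_{Kr}/(CR(r))\bigr)\le e^{CK}.
\end{equation}
Suppose that the proposition is false. Then $R(r)r^{-\alpha}$ is unbounded for
some $\alpha>0$. From now on $r$ tends to infinity along the records of this
sequence, and $R=R(r)$. Thus
\begin{equation}\label{eq-record}
R(\ep r)\le\ep^\alpha R\qquad(1/r\le\ep\le1).
\end{equation}
Apply \eqref{eq-sub} on the scale $r/K$ and use \eqref{eq-record}. This shows
that $\E e^{\lambda D_r/R}$ stays bounded for every fixed $\lambda$. We will
prove that $\E D_r=o(R)$. Then $\E e^{2D_r/R}\to1$, contrary to the definition
of $R$.

For $\rho,\ep>0$, $u\in\{\rho e_+,\rho e_-\}$ and $z\in\Z^2$, put
\[
X(z,u)=R^{-1}\max\{G(x,y):|x-z|\le\ep r,\ |y-z-ru|\le\ep r\},
\]
and let $X^H=\max(X,-H)$. For fixed $\rho,\ep,H$, the variables $X^H$ have a
bounded exponential moment, by \eqref{eq-sub}.

\medskip\noindent\emph{Step 1: $\liminf_r\E X^H(0,u)\ge0$ for all fixed
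$\rho,\ep,H$.}

Take $u=\rho e_+$, and suppose that $\E X^H\le-2\delta<0$ along a subsequence.
Fix a large $M$. Call a grid box of side $Mr$ \emph{bad} if
\[
\sum_{i=0}^{M-1}X^H([z+iru],u)>-\delta M
\]
for some point $z$ of the grid of mesh $\lfloor\ep r/4\rfloor$ lying within
$\ep r$ of the box. For a small fixed $\lambda>0$ we have
$\E e^{\lambda(X^H+\delta)}\le1-\lambda\delta/2$. Split the sum into a bounded
number of residue classes, so sparse that the constant of Lemma~\ref{lem-mix}
satisfies $\kappa(1-\lambda\delta/2)<1$. Chernoff's bound shows that a box is
bad with probability at most $CM^2e^{-cM}$, uniformly in $r$.

Cut a geodesic from $0$ to $[Ne_+]$ whenever its passage time crosses a multiple
of $\rho r$. Consider the empirical law of the displacements of the pieces,
divided by $\rho r$. It has bounded support, and its barycenter tends to $e_+$
in probability as $N\to\infty$. By Proposition~\ref{prop-rough} and
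Lemma~\ref{lem-animal}, its mean distance from $\B$ has expectation
$O(r^{-c_0})$. A probability measure on $\B$ whose barycenter is an extreme
point is a point mass. So, as $N\to\infty$ and then $r\to\infty$, the expected
proportion of pieces whose displacement is farther than $\ep r/(4M)$ from $ru$
tends to zero.

Group the pieces into stretches of $M$. Call a stretch \emph{exceptional} if it
contains such a piece or starts in a bad box. By Lemma~\ref{lem-animal}, the
expected proportion of exceptional stretches is as small as we wish when $M$,
then $r$, then $N$ are large. A stretch that is not exceptional has gain at most
$-\delta MR$. The gain of any stretch is at most a translate of $A_{CMr}$. By
\eqref{eq-sub}, this is at most $C'MR$ plus a variable with
$\|\cdot\|_*\le CR$, where $C$ and $C'$ do not depend on $M$.

One more application of Lemma~\ref{lem-animal} gives
$\limsup_N\E G(0,Ne_+)/N<0$ for suitable $M$ and $r$. This is impossible,
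because $\mu(e_+)=p\cdot e_+$. The case $u=\rho e_-$ is the same.

\medskip\noindent\emph{Step 2: $\PP(X(0,u)<-s)\to0$ for all fixed
$\rho,\ep,s>0$.}

We compare the two ways around a parallelogram. Let $u_1,\dots,u_{2m}$ consist
of $m$ copies of $\rho e_+$ followed by $m$ copies of $\rho e_-$. Put
\[
z_k=[r(u_1+\dots+u_{k-1})+kC_2\ep re],\qquad
y=m\rho re+(2m+1)C_2\ep re ,
\]
and let $S=\sum_kX^H(z_k,u_k)$. Define $S'$ in the same way, with the copies of
$\rho e_-$ first. Choose $C_2$ so large that all vectors leading from the
terminal ball of one term to the initial ball of the next lie in $\mathcal K$.
The same then holds for the vectors from $0$ to the first ball and from the last
ball to $y$.

The two terms of $S'$ next to its corner, one of each type, depend on the spins
in a box of radius $C\rho r$. Choose $m$ so large that, for all small $\ep$, the
sum $S$ does not depend on the spins in the double of this box. Let $\mathcal G$
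be generated by the spins outside that double. The constants in the rest of this
step do not depend on $\ep$ or $H$.

Put $W=G(0,y)/R$. Then $\E W\le0$, and $\E W^2\le C$ because
$y\in\mathcal K$. Join the maximizing pairs of consecutive terms by geodesics.
By superadditivity and \eqref{eq-record}, $W\ge\sum_kX(z_k,u_k)-E$, where
$E\ge0$ and $\E E\le C\ep^\alpha$. By Step 1, $\PP(X<-H)\le C/H$ for large $r$.
On the event that some term is truncated we use the Cauchy--Schwarz inequality.
This gives
\[
\E(S-W)_+\le\delta_1:=C(\ep^\alpha+H^{-1/2}).
\]
By Step 1 again, $\E(S-W)\ge-o(1)$. Hence $\E|S-W|\le2\delta_1+o(1)$, and each
term of $S$ has mean between $-o(1)$ and $\delta_1+o(1)$. The same holds for
$S'$, so that $\E|S-S'|\le4\delta_1+o(1)$.

Let $V$ be either of the two corner terms of $S'$, and let $f$ indicate that
$V>\E V$. All terms of $S'$, and $f$, are decreasing in the spins. The FKG
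inequality for the conditional measure gives
\[
\Cov(f,V\mid\mathcal G)\le\Cov(f,S'\mid\mathcal G)=\Cov(f,S'-S\mid\mathcal G).
\]
The left side is half the mean of $(f-f')(V-V')\ge0$ for two conditionally
independent copies. By Lemma~\ref{lem-mix} it is at least
$c\Cov(f,V)=\frac c2\E|V-\E V|$. Therefore $\E|V|\le C\delta_1+o(1)$.

Finally, $X$ is increasing in $\ep$, and $\delta_1$ can be made arbitrarily
small by decreasing $\ep$ and increasing $H$. This proves Step 2.

\medskip\noindent\emph{Step 3: $\E D_r=o(R)$.}

Fix $K\ge1$ and a small $\ep$. Let $x,y\in\La_{Kr}$ with $y-x\in\mathcal K$. If
$|y-x|>C\ep r$, both coordinates of $y-x$ in the basis $(e_+,e_-)$ exceed a
large multiple of $\ep r$. We can then go from $x$ to $y$ through the maximizing
pairs of two variables $X(z,\rho e_+)$ and $X(z',\rho'e_-)$, using three
connecting moves that lie in $\mathcal K$ and have length at most $C\ep r$. Here
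$z,z'$ can be taken in a grid of mesh $\lfloor\ep r\rfloor$, and $\rho,\rho'$
among the multiples of $\ep$. If $|y-x|\le C\ep r$, one connecting move is
enough.

For fixed $\ep$, only boundedly many variables $X$ occur. By Step 2 they all
exceed $-\ep$ with probability tending to one. The loss of gain in a connecting
move is at most the largest of $C\ep^{-2}$ translates of $B_{C\ep r}$. By
\eqref{eq-record} this maximum has mean at most $C\ep^\alpha\log(1/\ep)R$. So
$B_{Kr}/R\to0$ in probability, and by \eqref{eq-sub} also in mean.

Choose $L$ so large that $Lre\pm x\in\mathcal K$ for all $x\in\La_r$. Passing
through the maximizing pair for $A_r$, we get
$G(-Lre,Lre)\ge A_r-2B_{Kr}$ for a suitable fixed $K$. The left side has
nonpositive mean, so $\E A_r\le2\E B_{Kr}=o(R)$. This completes the proof.
\end{proof}

\subsection{Short edges and corners}

Let $\theta$ be the constant of Lemma~\ref{lem-many} for $\ep=3/8$. It does not
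depend on $a$ or $b$. The gain of a path from $x$ to $y$ is $p\cdot(y-x)$ minus
its passage time.

\begin{lem}\label{lem-flip}
Let $\delta\in(0,1)$ and $|v|\to\infty$. Let $E_v$ be the event that some path
in $\La_{C|v|}$ is $(\theta,|v|^{1-\delta})$-narrow about $v$, comes within
$\theta|v|$ of both $0$ and $v$, and has gain at least $-|v|^{\delta/4}$. Then
$\limsup\PP(E_v)<1$.
\end{lem}

\begin{proof}
Suppose that $\PP(E_v)\to1$ along a sequence. With probability at least $c$, the
event $E_v$ occurs, the cluster of Lemma~\ref{lem-many} exists, and its sign is
$+$. Select the cluster as a function of the edges alone. Reversing its sign
then preserves the measure, and it increases the gain of the path by at least
$c|v|^{\delta/2}$. So $\PP(A_{C|v|}\ge c|v|^{\delta/2})\ge c$, which contradicts
Proposition~\ref{prop-quiet}.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm-flat}(i).} Put $\theta_0=\theta/2$ and
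suppose that the edge subtends a smaller angle. Let $\eta>0$ be small. By
Proposition~\ref{prop-quiet}, with probability tending to one,
$G(0,ne)\ge-n^\eta$ and $A_{Cn}\le n^\eta$. Every subpath of a geodesic from $0$
to $[ne]$ then has gain at least $-3n^\eta$.

By Proposition~\ref{prop-rough}, it follows that with probability tending to one
every chord $w$ with $|w|\ge n^{1/3}$ satisfies $\mu(w)-p\cdot w=o(|w|)$. Its
direction is thus within $o(1)$ of the directions of the edge. Hence
$\PP(E_{ne})\to1$ with $\delta=1/2$, contrary to Lemma~\ref{lem-flip}.\qed

\medskip\noindent\emph{Proof of Theorem~\ref{thm-flat}(ii).} Suppose that
$q\ne p$ also supports $\B$ at $e_+$. Let $G_q$ be the gain defined with $q$ in
place of $p$, and let $\eta>0$ be much smaller than $c_0$. Cut a geodesic from
$0$ to $[Ne_+]$ into pieces of $n$ steps, and let $N\to\infty$.

For both $G$ and $G_q$, the total over the pieces has mean $o(N)$. By
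Lemma~\ref{lem-animal} and Propositions~\ref{prop-quiet} and~\ref{prop-rough},
the positive parts contribute on average at most $n^{o(1)}$ and $Cn^{1-c_0}$ per
piece, respectively. The same is therefore true of the negative parts. By
Markov's inequality, an expected proportion at least $1/2$ of the pieces satisfy
\[
G\ge-n^\eta,\qquad G_q\ge-Cn^{1-c_0}.
\]
By Lemma~\ref{lem-animal} for indicators, the probability that some geodesic of
$n$ steps with these two properties starts in $\La_n$ is bounded away from zero.

By the same two propositions, outside an event of probability $o(1)$, every
subpath of such a geodesic has $|G|\le3n^\eta$ and $|G_q|\le Cn^{1-c_0}$. The
difference $G-G_q$ is a nonzero linear function of the displacement, and it
vanishes on $\R e_+$. So the geodesic stays within $w=Cn^{1-c_0}$ of the line
through its starting point in direction $e_+$, and advances at least $cn$ along
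that line. By a union bound and translation invariance, a geodesic with all
these properties starts at $0$ with probability at least $cn^{-2}$.

Put $v=n^{1-c_0/2}e_+$. Let $F$ be the event that some geodesic with gain at
least $-3n^\eta$ runs from within $3w$ of $0$ to within $3w$ of $v$ and stays
within $3w$ of $\R e_+$. This event depends on the spins in $\La_{C|v|}$. For
any fixed large $L$, the translates of $F$ by $[iLv]$,
$0\le i<k:=\lfloor cn^{c_0/2}/L\rfloor$, all occur with probability at least
$cn^{-2}$. By Lemma~\ref{lem-mix},
\[
cn^{-2}\le\bigl(\kappa(cL)\,\PP(F)\bigr)^k .
\]
Letting $n\to\infty$ and then $L\to\infty$ shows that $\PP(F)\to1$. But for
large $n$, the event $F$ implies $E_v$ with $\delta=c_0/4$. This contradicts
Lemma~\ref{lem-flip}. The endpoint $e_-$ is treated in the same way.\qed

\medskip
By (i) there are only finitely many flat edges, and by (ii) no two of them meet.
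The closed curve $\partial\B$ is connected and is not a segment, so it is not a
finite disjoint union of closed segments. Hence the regular points form a
nonempty open set, and the proof of Theorem~\ref{thm-flat} is complete.

\end{document}
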